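\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Jac{{\rm Jac}\,}
\def\lk{{\rm lk}}

\title{Min-max theory and the sine energy of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sine energy of Kusner--Sullivan and Langevin--O'Hara is a M\"obius invariant energy of links that is smaller than the M\"obius cross energy. We prove that its minimum over non-split two-component links is $2\pi^2$, and that only the standard Hopf link attains it. As a consequence, the Hopf link minimizes every M\"obius invariant two-point energy with convex integrand. The proof applies min-max theory to a new five-parameter family of Gauss maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\gamma_1,\gamma_2)$ be a link in $\R^n$, by which we mean two disjoint rectifiable closed curves, each parametrized by $S^1$ with constant nonzero speed. On the torus $T^2=S^1\times S^1$ set
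$$
u(s,t)=\frac{\gamma_1(s)-\gamma_2(t)}{|\gamma_1(s)-\gamma_2(t)|},\qquad
e(s,t)=\frac{|\gamma_1'(s)||\gamma_2'(t)|}{|\gamma_1(s)-\gamma_2(t)|^2}.
$$
The {\it conformal angle} $\theta(s,t)\in[0,\pi]$ is the angle between the vectors $\gamma_1'$ and $2\langle\gamma_2',u\rangle u-\gamma_2'$. Equivalently, it is the angle between the two circles through $\gamma_1(s)$ and $\gamma_2(t)$ that are tangent to $\gamma_1$ and to $\gamma_2$, respectively. Both $e$ and $\theta$ are M\"obius invariant. Hence so is
$$
E_F(\gamma_1,\gamma_2)=\int_{T^2}F(\theta)\,e\,ds\,dt
$$
for every continuous $F:[0,\pi]\to\R$. Since $\theta$ is the only M\"obius invariant of two points with a tangent direction at each, these are all the invariant energies given by a continuous two-point integrand of first order.

The choice $F=1$ gives the M\"obius cross energy $E$ of \cite{freedman-he-wang,ohara}. The choice $F=\sin$ gives the {\it sine energy} $E_{\sin}$. Energies defined by the conformal angle go back to the cosine formula of Doyle and Schramm and to Kusner and Sullivan \cite{kusner-sullivan}. Langevin and O'Hara \cite{langevin-ohara} studied $E_{\sin}$ as the integral of the imaginary part of the infinitesimal cross ratio; see also \cite{ohara-survey}. In $\R^3$ it lies between the linking number and the M\"obius cross energy:
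$$
4\pi|\lk(\gamma_1,\gamma_2)|\leq E_{\sin}(\gamma_1,\gamma_2)\leq E(\gamma_1,\gamma_2).
$$

The {\it standard Hopf link} is the pair of great circles $S^3\cap(\R^2\times\{0\})$ and $S^3\cap(\{0\}\times\R^2)$. It has $\theta=\pi/2$ and $E_F=2\pi^2F(\pi/2)$. Agol, Marques and Neves \cite{agol-marques-neves}, using earlier work of He \cite{he}, proved the conjecture of Freedman, He and Wang that this link minimizes $E$ among non-split links. Li and Li \cite{li-li} recently obtained a gap theorem for $E$ near it. These results give no lower bound for $E_{\sin}$, whose integrand vanishes at $\theta=0$ and $\theta=\pi$. To our knowledge its minimum was not known, and the best lower bound was $4\pi$. We determine the minimum here.

\subsection{Main Theorem}{\em Every non-split link $(\gamma_1,\gamma_2)$ in $\R^3$ satisfies
$$E_{\sin}(\gamma_1,\gamma_2)\geq 2\pi^2.$$
Equality holds if and only if a M\"obius transformation takes $(\gamma_1,\gamma_2)$ to the standard Hopf link, up to orientation and reparametrization.}

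\medskip

The integral of $e\cos\theta$ is always zero. Modulo this term, the sine is the smallest convex integrand with a given value at $\pi/2$. This leads to the following consequence.

\subsection{Corollary}\label{universal}{\em Suppose that $F(\pi/2)>0$ and that, for some $b\in\R$,
\begin{equation}\label{support}
F(\theta)\geq F(\pi/2)\sin\theta+b\cos\theta\qquad\mbox{for all }\theta\in[0,\pi].
\end{equation}
Then the standard Hopf link is the unique minimizer of $E_F$ among non-split links, up to M\"obius transformations. Condition \eqref{support} holds whenever $\xi\mapsto|\xi|F(\angle(\xi,e_1))$ is convex on $\R^3$. It also holds for $F=(1-\cos\theta)^a$ with any $a>0$.

Moreover, every non-split link satisfies $E^2\geq 4\pi^4+(E_{|\cos|})^2$.}

\subsection{Remark} Some hypothesis on $F$ is needed. The great circles $(e^{is},0)$ and $(ke^{it},\sqrt{1-k^2}\,e^{it})$ in $S^3\subset\mathbb C^2$ have $\cos\theta=-k\cos(s-t)+O(k^2)$. For $F=\sin^a\theta$ this gives $E_F=2\pi^2\big(1+\frac{2-a}{4}k^2+O(k^3)\big)$, so the Hopf link is not a minimizer when $a>2$. Corollary \ref{universal} covers $0\leq a\leq1$. We do not decide the range $1<a\leq2$.

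\medskip

Here is an outline of the proof. The strategy is that of \cite{agol-marques-neves}: the Gauss maps of the conformal images of a link in $\R^4$ form a four-parameter family of tori in $S^3$, and a fifth parameter is needed to sweep each torus out to zero. The four-parameter family has area at most $E_{\sin}$. The fifth parameter of \cite{agol-marques-neves} dilates one component relative to the other, and this destroys the bound by $e\sin\theta$ (Remark \ref{dilation}). We replace it by a different construction.

Fix $q\in\R^3$ and invert the link about a point of $\R^4$ at distance $h$ from $\R^3$, directly below $q$. The resulting Gauss map has two useful properties:
\begin{itemize}
\item it sends $\{|\gamma_1-q|\leq|\gamma_2-q|\}$ to the northern hemisphere of $S^3$, and $\{|\gamma_1-q|\geq|\gamma_2-q|\}$ to the southern hemisphere;
\item on $\{|\gamma_1-q|=|\gamma_2-q|\}$ it does not depend on $h$.
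\end{itemize}
We may therefore use one height $h_+$ on the first region and another height $h_-$ on the second. The two pieces fit together to form a cycle of area at most $E_{\sin}$, which depends on the five parameters $(q,h_+,h_-)$. We then apply the following result. In it, $\mathcal Z_2(S^3)$ is the space of integral $2$-cycles in $S^3$, ${\bf M}$ is the mass, $I=[0,1]$, and $B_r(p)$ is a geodesic ball in $S^3$.

\subsection{Theorem}\label{width}(Marques--Neves) {\em Let $\Phi:I^4\times I\to\mathcal Z_2(S^3)$ be continuous in the flat topology, with bounded mass. Assume that
\begin{itemize}
\item[(a)] $\Phi(x,0)=\Phi(x,1)=0$ for all $x\in I^4$;
\item[(b)] $\Phi(x,\tau)=\partial B_{\pi\tau}(Q(x))$ for $x\in\partial I^4$, where $Q:\partial I^4\to S^3$ is continuous and has degree $\pm1$;
\item[(c)] $\lim_{r\to0}\sup\{{\bf M}(\Phi(y)\llcorner B_r(p)):y\in I^5,\ p\in S^3\}=0$.
\end{itemize}
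Then $\sup_{y\in I^5}{\bf M}(\Phi(y))\geq2\pi^2$.}

\medskip

This combines Corollary 9.2 and Theorem B of \cite{marques-neves}. It is the ``$2\pi^2$ Theorem'' of \cite[Section 3]{neves}, and \cite[Section 6]{agol-marques-neves} explains how the hypotheses of \cite{marques-neves} are checked.

The use of dominated convergence in Section \ref{continuity} and the idea of retracting hemispheres in Section \ref{extension} are adapted from \cite{agol-marques-neves}. The family itself and the treatment of the equality case are new.

\section{Canonical family}

We will often use the following fact: the derivative of a locally Lipschitz map vanishes almost everywhere on each of its level sets. In particular, $\gamma_i^{-1}(p)$ has measure zero for every point $p$. The first lemma is well known.

\subsection{Lemma}\label{invariance}{\em The functions $e$ and $\theta$ are unchanged by M\"obius transformations of $\R^n\cup\{\infty\}$, and $\int_{T^2}e\cos\theta\,ds\,dt=0$.}

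\begin{proof}
A M\"obius transformation $f$ with conformal factor $|f'|$ satisfies
$$|f(x)-f(y)|^2=|f'(x)||f'(y)||x-y|^2.$$
Hence $e$ is invariant, and $\log|\gamma_1-\gamma_2|$ changes by a function of $s$ plus a function of $t$. Both remaining claims now follow from
$$
\partial_t\partial_s\log|\gamma_1-\gamma_2|=\frac{2\langle\gamma_1',u\rangle\langle\gamma_2',u\rangle-\langle\gamma_1',\gamma_2'\rangle}{|\gamma_1-\gamma_2|^2}=e\cos\theta .\qedhere
$$
\end{proof}

The map $u:T^2\to S^{n-1}$ is the {\it Gauss map} of the link. The next lemma sharpens \cite[Lemma 2.1 (i)]{agol-marques-neves}.

\subsection{Lemma}\label{jacobian}{\em For a link in $\R^n$ we have $|\Jac u|\leq e\sin\theta$ almost everywhere. At a point where equality holds and $\sin\theta>0$,
$$\langle\gamma_1',\gamma_1-\gamma_2\rangle=\langle\gamma_2',\gamma_1-\gamma_2\rangle=0.$$}

\begin{proof}
Put $r=|\gamma_1-\gamma_2|$, $\xi=\gamma_1'$ and $\eta=2\langle\gamma_2',u\rangle u-\gamma_2'$. Let $\perp$ denote orthogonal projection onto $u^\perp$. Then $\partial_su=\xi^\perp/r$ and $\partial_tu=\eta^\perp/r$, so
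$$
|\Jac u|=\frac{|\xi^\perp\wedge\eta^\perp|}{r^2}\leq\frac{|\xi\wedge\eta|}{r^2}=e\sin\theta .
$$
If $\xi\wedge\eta\neq0$, equality means that the plane spanned by $\xi$ and $\eta$ is orthogonal to $u$.
\end{proof}

From now on $(\gamma_1,\gamma_2)$ is a fixed link in $\R^3=\R^3\times\{0\}\subset\R^4$, and $u$, $e$, $\theta$ refer to it. We write the Gauss maps of its inversions in a form that extends to a compact parameter space. Let
$$K=\overline B^3\times[0,\pi/2].$$
For $(w,\beta)\in K$ set $\lambda=\sqrt{1-|w|^2}$ and define, on $T^2$,
$$
A=\lambda\gamma_1-w,\qquad B=\lambda\gamma_2-w,\qquad\varphi_w=-\langle u,A+B\rangle,
$$
$$
N_{w,\beta}=\Big((\cos^2\beta+|B|^2\sin^2\beta)\,u+\varphi_w\sin^2\beta\;B,\ \ \varphi_w\sin\beta\cos\beta\Big)\in\R^3\times\R .
$$
The set $S_w=\{A=0\}\cup\{B=0\}$ is closed and has measure zero. It is empty unless $|w|<1$ and $w/\lambda$ lies on the link.

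\subsection{Lemma}\label{basic}{\em The vector $N_{w,\beta}$ does not vanish on $T^2\setminus S_w$. On that set, the map $G_{w,\beta}=N_{w,\beta}/|N_{w,\beta}|$ has the following properties.
\begin{itemize}
\item[(i)] If $|w|<1$ and $\beta>0$, then $G_{w,\beta}$ is the Gauss map of the image of the link under the inversion of $\R^4$ centered at $(w,-\cot\beta)/\lambda$. If $\beta=0$, then $G_{w,\beta}=u$.
\item[(ii)] If $|w|=1$, then $\varphi_w=2\langle u,w\rangle$ and
$$G_{w,\beta}=u-\langle u,w\rangle w+\langle u,w\rangle(\cos2\beta\,w+\sin2\beta\,e_4).$$
\item[(iii)] We have $\varphi_w\langle G_{w,\beta},e_4\rangle\geq0$, and $\langle G_{w,\beta},e_4\rangle=0$ if $\beta\in\{0,\pi/2\}$. On $\{\varphi_w=0\}$ we have $G_{w,\beta}=u$ for every $\beta$.
\item[(iv)] $|\Jac G_{w,\beta}|\leq e\sin\theta$ almost everywhere.
\end{itemize}}

\begin{proof}
Suppose that $|w|<1$ and $\beta>0$, and put $k=\cot\beta$ and $r=|\gamma_1-\gamma_2|$. Up to a translation, the inversion in (i) sends $\gamma_1$ and $\gamma_2$ to
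$$
x=\frac{\lambda\,(A,k)}{|A|^2+k^2},\qquad y=\frac{\lambda\,(B,k)}{|B|^2+k^2}.
$$
We have $A-B=\lambda ru$ and $|B|^2-|A|^2=\lambda r\varphi_w$. Therefore
$$
x-y=\lambda^2r\,\frac{\big((|B|^2+k^2)u+\varphi_wB,\ k\varphi_w\big)}{(|A|^2+k^2)(|B|^2+k^2)},
$$
which is a positive multiple of $N_{w,\beta}$. Comparing with the inversion formula $|x-y|^2=\lambda^4r^2(|A|^2+k^2)^{-1}(|B|^2+k^2)^{-1}$, we get
$$
|N_{w,\beta}|^2=(\cos^2\beta+|A|^2\sin^2\beta)(\cos^2\beta+|B|^2\sin^2\beta).
$$
By continuity this holds for all $(w,\beta)\in K$. Hence $N_{w,\beta}\neq0$ off $S_w$, and (i) follows.

Item (ii) is the case $A=B=-w$ of the definition, and (iii) can be read off from the definition. By (i) and (ii), $G_{w,\beta}$ is always the Gauss map of a M\"obius image of the link, composed with a linear isometry. So (iv) follows from Lemmas \ref{invariance} and \ref{jacobian}.
\end{proof}

\subsection{Definition}\label{family} For $\kappa=(w,\beta)\in K$ and $z\in[-1,1]$, let
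$$
\beta_\pm=(1-|z|)\beta+\frac\pi2\max\{\pm z,0\}\in[0,\pi/2].
$$
Define $g_{(\kappa,z)}:T^2\setminus S_w\to S^3$ by
$$
g_{(\kappa,z)}=\begin{cases}G_{w,\beta_+}&\mbox{on }\{\varphi_w\geq0\},\\ G_{w,\beta_-}&\mbox{on }\{\varphi_w\leq0\}.\end{cases}
$$
The {\it canonical family} of the link is the family of currents
$$
C(\kappa,z)(\omega)=\int_{T^2\setminus S_w}g_{(\kappa,z)}^*\omega,\qquad\omega\mbox{ a smooth $2$-form on }\R^4.
$$

By Lemma \ref{basic} (iii) the two formulas agree on $\{\varphi_w=0\}$, so $g_{(\kappa,z)}$ is locally Lipschitz. At almost every point of $\{\varphi_w=0\}$, the maps $g_{(\kappa,z)}$, $G_{w,\beta_+}$ and $G_{w,\beta_-}$ all have the same derivative as $u$. Lemma \ref{basic} (iv) thus gives
\begin{equation}\label{area.bound}
|\Jac g_{(\kappa,z)}|\leq e\sin\theta\quad\mbox{almost everywhere.}
\end{equation}

\subsection{Remark}\label{dilation} The family of \cite{agol-marques-neves} consists of Gauss maps of pairs $(x,ay)$, where $(x,y)$ is a conformal image of the link in $S^3$ and $a>0$. It does not satisfy \eqref{area.bound}. If an arc of $x$ and an arc of $y$ lie on one small circle, then $\sin\theta=0$ on their product, while $x'\wedge y'\wedge(x-ay)$ is in general nonzero for $a\neq1$.

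\section{Continuity of canonical family}\label{continuity}

Let $X$ be a compact metric space. Consider locally Lipschitz maps $g_x:T^2\setminus S_x\to S^3$, $x\in X$, where each $S_x$ is a closed set of measure zero. We call this family {\it admissible} if
\begin{itemize}
\item $S_x=\emptyset$ for a dense set of $x\in X$;
\item $|\Jac g_x|\leq e\sin\theta$ almost everywhere, for every $x$;
\item whenever $x_j\to x$, we have $g_{x_j}\to g_x$ and $Dg_{x_j}\to Dg_x$ almost everywhere.
\end{itemize}
We write $T_x$ for the current $\omega\mapsto\int g_x^*\omega$, and $J(x)=\int|\Jac g_x|\,ds\,dt$. Then ${\bf M}(T_x)\leq J(x)\leq E_{\sin}(\gamma_1,\gamma_2)$.

\subsection{Lemma}\label{admissible}{\em For an admissible family, $J$ is continuous, $x\mapsto T_x$ is a map into $\mathcal Z_2(S^3)$ that is continuous in the flat topology, and
$$\lim_{r\to0}\sup\{{\bf M}(T_x\llcorner B_r(p)):x\in X,\ p\in S^3\}=0.$$}

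\begin{proof}
The function $e$ is bounded. By dominated convergence, $J$ is continuous and $x\mapsto T_x$ is weakly continuous. If $S_x=\emptyset$, then $T_x$ is a Lipschitz image of $T^2$, hence an integral cycle. By the Federer--Fleming theorem \cite[Theorem 27.3]{simon}, every $T_x$ is an integral cycle. Under a mass bound, weak and flat convergence of integral cycles agree \cite[Theorem 31.2]{simon}.

If the last claim fails, there are $\delta>0$, $x_j\to x$, $p_j\to p$ and $r_j\to0$ with
$$\int_{\{g_{x_j}\in B_{r_j}(p_j)\}}|\Jac g_{x_j}|\,ds\,dt\geq\delta.$$
The reverse Fatou lemma gives $\int_{\{g_x=p\}}|\Jac g_x|\,ds\,dt\geq\delta$. This is impossible, because $Dg_x=0$ almost everywhere on $\{g_x=p\}$.
\end{proof}

The set $K$ is a topological $4$-ball. Define $\nu:\partial K\to S^3$ by
$$\nu(w,\beta)=-\sin2\beta\,w+\cos2\beta\,e_4 .$$
This map sends the faces $\beta=0$ and $\beta=\pi/2$ to $e_4$ and $-e_4$. It maps the rest of $\partial K$ homeomorphically onto $S^3\setminus\{\pm e_4\}$. So $\nu$ has degree $\pm1$. For $n\in S^3$, let $H(n)$ be the closed hemisphere centered at $n$.

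\subsection{Proposition}\label{boundary}{\em The family $g_{(\kappa,z)}$, $(\kappa,z)\in K\times[-1,1]$, is admissible. Moreover:
\begin{itemize}
\item[(i)] $C(\kappa,1)=C(\kappa,-1)=0$ for all $\kappa\in K$.
\item[(ii)] If $\kappa\in\partial K$, then $g_{(\kappa,z)}$ takes values in $H(\nu(\kappa))$ for $z\geq0$, and in $H(-\nu(\kappa))$ for $z\leq0$.
\item[(iii)] There is an integer $\varepsilon$ with $|\varepsilon|=|\lk(\gamma_1,\gamma_2)|$ such that
$$C(\kappa,0)=\varepsilon\,\partial B_{\pi/2}(\nu(\kappa))\quad\mbox{for all }\kappa\in\partial K.$$
\end{itemize}}

\begin{proof}
The link has measure zero in $\R^3$, so $S_w=\emptyset$ for a dense set of $w$. The Jacobian bound is \eqref{area.bound}.

Let $(\kappa_j,z_j)\to(\kappa,z)$. Fix $(s,t)\notin S_w$ at which both curves are differentiable. The values and first derivatives of $G_{w_j,\beta_{\pm,j}}$ at $(s,t)$ converge to those of $G_{w,\beta_\pm}$. If $\varphi_w(s,t)\neq0$, then $\varphi_{w_j}(s,t)$ has the same sign for large $j$, and the required convergence follows. At almost every point of $\{\varphi_w=0\}$, the value and derivative of each $g_{(\kappa_j,z_j)}$ are those of one of its two branches, and both branches converge to the value and derivative of $g_{(\kappa,z)}$. So the family is admissible.

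(i) If $z=\pm1$, then $\{\beta_+,\beta_-\}=\{0,\pi/2\}$. By Lemma \ref{basic} (iii), $g_{(\kappa,z)}$ takes values in the equator $S^3\cap\R^3$. By the Constancy Theorem \cite[Theorem 26.27]{simon}, $C(\kappa,z)$ is an integer multiple of the equator, and by Lemma \ref{admissible} the multiple does not depend on $\kappa$. When $|w|=1$, Lemma \ref{basic} (ii) gives $\langle g_{(\kappa,\pm1)},w\rangle=\mp|\langle u,w\rangle|$. The map then omits an open half of the equator, so the multiple is zero.

(ii) Suppose $z\geq0$, so that $\beta_-\leq\beta\leq\beta_+$. If $|w|=1$, then
$$
\langle G_{w,\beta_\pm},\nu(\kappa)\rangle=\tfrac12\,\varphi_w\sin(2\beta_\pm-2\beta),
$$
which is nonnegative on $\{\pm\varphi_w\geq0\}$. If $\beta=0$, then $\beta_-=0$, and Lemma \ref{basic} (iii) gives $\langle g_{(\kappa,z)},e_4\rangle\geq0$. If $\beta=\pi/2$, then $\beta_+=\pi/2$, and the same lemma gives $\langle g_{(\kappa,z)},e_4\rangle\leq0$. For $z\leq0$ the roles of $\beta_+$ and $\beta_-$ are exchanged, and all these signs are reversed.

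(iii) By (ii), $g_{(\kappa,0)}$ takes values in $\partial B_{\pi/2}(\nu(\kappa))$. So $C(\kappa,0)$ is an integer multiple of this sphere, and the multiple is constant on the connected set $\partial K$. When $\beta=0$ we have $g_{(\kappa,0)}=u$, whose degree is the linking number up to sign.
\end{proof}

\section{Extension of family}\label{extension}

Theorem \ref{width} requires round spheres on the boundary of the parameter space. We obtain them by adding a collar to $K$, on which the hemispheres of Proposition \ref{boundary} (ii) are contracted.

For $n\in S^3$ and $\mu\in[0,1]$, define $R_{n,\mu}$ on $B_\pi(n)$ by
$$R_{n,\mu}(\exp_n\zeta)=\exp_n(\mu\zeta).$$
This map is smooth in all its variables. At distance $r$ from $n$, its differential multiplies radial vectors by $\mu$ and the orthogonal ones by $\sin(\mu r)/\sin r$. Hence $|DR_{n,\mu}|\leq1$ on $H(n)$.

Let $\widehat K$ be the $4$-ball obtained by attaching $\partial K\times[0,1]$ to $K$ along $\partial K\times\{0\}$. For $(\kappa,\rho)\in\partial K\times[0,1]$ and $z\in[-1,1]$, set
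$$
g_{((\kappa,\rho),z)}=R_{n,\,1-|z|\min\{1,2\rho\}}\circ g_{(\kappa,\,z\min\{1,2-2\rho\})},
$$
where $n=\nu(\kappa)$ if $z\geq0$ and $n=-\nu(\kappa)$ if $z\leq0$. By Proposition \ref{boundary} (ii), the inner map takes values in $H(n)$. When $z=0$ or $\rho=0$, the outer map is the identity. So the definition is unambiguous and extends Definition \ref{family}. We write $\widehat C:\widehat K\times[-1,1]\to\mathcal Z_2(S^3)$ for the associated currents.

\subsection{Proposition}\label{extended}{\em The extended family is admissible, and
\begin{itemize}
\item[(i)] $\widehat C(\cdot,1)=\widehat C(\cdot,-1)=0$;
\item[(ii)] $\widehat C((\kappa,1),z)=\varepsilon\,\partial B_{(1-z)\pi/2}(\nu(\kappa))$ for all $\kappa\in\partial K$ and $z\in[-1,1]$;
\item[(iii)] $\sup{\bf M}(\widehat C)\leq\max_{K\times[-1,1]}J$.
\end{itemize}}

\begin{proof}
Admissibility and (iii) follow from Proposition \ref{boundary}, the smoothness of $R$, and the bound $|DR_{n,\mu}|\leq1$ on $H(n)$.

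Let $z=\pm1$. If $\rho\leq1/2$, the current is a push-forward of $C(\kappa,\pm1)=0$. If $\rho\geq1/2$, the map $R_{n,0}$ is constant. Together with Proposition \ref{boundary} (i), this proves (i).

For $\rho=1$ the current is $(R_{n,1-|z|})_\#C(\kappa,0)$. If $z\geq0$, then (ii) follows from Proposition \ref{boundary} (iii). If $z\leq0$, we use in addition the identity $\partial B_r(\nu)=-\partial B_{\pi-r}(-\nu)$, and obtain
$$
\widehat C((\kappa,1),z)=-\varepsilon\,\partial B_{(1+z)\pi/2}(-\nu(\kappa))=\varepsilon\,\partial B_{(1-z)\pi/2}(\nu(\kappa)).\qedhere
$$
\end{proof}

\section{Min-max family}

In this section we assume that $|\lk(\gamma_1,\gamma_2)|=1$, so that $\varepsilon=\pm1$. Fix a homeomorphism $f:I^4\to\widehat K$.

\subsection{Definition} The {\it min-max family} of the link is
$$\Phi:I^4\times I\to\mathcal Z_2(S^3),\qquad\Phi(x,\tau)=\varepsilon\,\widehat C(f(x),1-2\tau).$$

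\subsection{Theorem}\label{large.slice}{\em The map $\Phi$ satisfies the hypotheses of Theorem \ref{width}. Consequently there is $(\kappa,z)\in K\times[-1,1]$ with
$$
2\pi^2\leq\int_{T^2}|\Jac g_{(\kappa,z)}|\,ds\,dt\leq E_{\sin}(\gamma_1,\gamma_2).
$$}

\begin{proof}
Continuity, the mass bound and hypothesis (c) follow from Lemma \ref{admissible} and Proposition \ref{extended}. Hypothesis (a) is Proposition \ref{extended} (i). For $x\in\partial I^4$, write $f(x)=(\kappa,1)$ and put $Q(x)=\nu(\kappa)$. Then $Q$ has degree $\pm1$, and (b) is Proposition \ref{extended} (ii).

Theorem \ref{width} and Proposition \ref{extended} (iii) now show that the maximum of the continuous function $J$ on $K\times[-1,1]$ is at least $2\pi^2$. The upper bound is \eqref{area.bound}.
\end{proof}

\section{Proof of the Main Theorem}

Let $(\gamma_1,\gamma_2)$ be non-split. Since $2\pi^2<8\pi$, we may assume that $E_{\sin}(\gamma_1,\gamma_2)<8\pi$. A crossing count, in the spirit of \cite{freedman-he-wang}, then determines the linking number.

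\subsection{Lemma}{\em We have $|\lk(\gamma_1,\gamma_2)|=1$.}

\begin{proof}
The Gauss map $u:T^2\to S^2$ is onto. Indeed, if it omitted a direction $p$, then $\gamma_1-\tau p$ would be disjoint from $\gamma_2$ for all $\tau\geq0$, and the link would be split. By the area formula and Lemma \ref{jacobian},
$$\int_{S^2}\#u^{-1}(p)\,dp\leq E_{\sin}(\gamma_1,\gamma_2)<8\pi .$$
So a set of points $p$ of positive measure have exactly one preimage. For almost every $p$, the degree of $u$ is the signed number of preimages. Hence the degree is $\pm1$.
\end{proof}

Theorem \ref{large.slice} now gives $E_{\sin}(\gamma_1,\gamma_2)\geq2\pi^2$.

For the equality case we cannot appeal to regularity of minimizers, because the integrand is degenerate. We use the following lemma instead. For $W\subset T^2$, write $W_s=\{t:(s,t)\in W\}$ and $W^t=\{s:(s,t)\in W\}$.

\subsection{Lemma}\label{orthogonal}{\em Let $(x,y)$ be a M\"obius image of $(\gamma_1,\gamma_2)$, either in $\R^3\cup\{\infty\}$ or in the unit sphere $S^3\subset\R^4$. Let $W\subset T^2$ be a measurable set on which
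$$\langle x'(s),x(s)-y(t)\rangle=\langle y'(t),x(s)-y(t)\rangle=0.$$
In the first case, $W$ has measure zero. In the second case, for almost every $s$ with $|W_s|>0$ there is a $2$-plane $\Pi\subset\R^4$ such that $x(s)\in\Pi^\perp$ and $y(t)\in\Pi$ for almost every $t\in W_s$.}

\begin{proof}
After removing a null set from $W$, we may assume that $x'$ and $y'$ exist and are nonzero on $W$. We make two observations for fixed $t$.

First, the function $s\mapsto\langle y'(t),x(s)-y(t)\rangle$ vanishes on $W^t$. Hence $\langle x'(s),y'(t)\rangle=0$ for almost every $s\in W^t$.

Second, $x'$ cannot be parallel to a fixed vector $v\neq0$ on a subset of $W^t$ of positive measure. Otherwise $\langle v,x(s)-y(t)\rangle=0$ on that subset, and differentiating gives $\langle v,x'\rangle=0$ almost everywhere on it.

Now let $t,t'$ be such that $S=W^t\cap W^{t'}$ has positive measure. Almost everywhere on $S$, the vector $x'$ is orthogonal to $y'(t)$, $y'(t')$ and $y(t)-y(t')$.

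In the first case, suppose that $y(t)\neq y(t')$. Then these three vectors span at least a plane, because if $y'(t)$ and $y'(t')$ are parallel, they are orthogonal to both $x-y(t)$ and $x-y(t')$ on $S$, and hence to $y(t)-y(t')$. This contradicts the second observation. So $y(t)=y(t')$, which happens only for a null set of pairs $(t,t')$. Therefore
$$\int|W_s|^2\,ds=\iint|W^t\cap W^{t'}|\,dt\,dt'=0 .$$

In the second case, let $\Pi(t)={\rm span}\{y(t),y'(t)\}$. Since $x'\perp x$, the vector $x'$ is orthogonal to $\Pi(t)+\Pi(t')$ almost everywhere on $S$. By the second observation, $\Pi(t)=\Pi(t')$. By Fubini's theorem, for almost every $s$ the plane $\Pi(t)$ equals a fixed plane $\Pi$ for almost every $t\in W_s$. If $|W_s|>0$, then $y$ takes infinitely many values in the circle $\Pi\cap S^3$ at these $t$, so the corresponding vectors $y'(t)$ span $\Pi$. Each of them is orthogonal to $y(t)$ and to $x(s)-y(t)$. Hence $x(s)\in\Pi^\perp$.
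\end{proof}

Suppose now that $E_{\sin}(\gamma_1,\gamma_2)=2\pi^2$, and take $(\kappa,z)$ as in Theorem \ref{large.slice}. Then equality holds almost everywhere in \eqref{area.bound}. Let
$$W_\pm=\{\sin\theta>0\}\cap\{\pm\varphi_w\geq0\}.$$
By Lemma \ref{basic}, $G_{w,\beta_\pm}$ is, up to a linear isometry, the Gauss map of $(\sigma_\pm\circ\gamma_1,\sigma_\pm\circ\gamma_2)$. Here $\sigma_\pm$ is a M\"obius map from $\R^3\cup\{\infty\}$ onto itself or onto a round $3$-sphere in $\R^4$. In the latter case we may assume, after a translation and a dilation, that this sphere is $S^3$. By Lemma \ref{jacobian}, Lemma \ref{orthogonal} applies to $\sigma_\pm$ and $W_\pm$, up to a null set.

Given a round circle $D$, define $D^\pm$ as follows. If $\sigma_\pm$ maps onto $S^3$ and $\sigma_\pm(D)=\Pi\cap S^3$ is a great circle, let $D^\pm=\sigma_\pm^{-1}(\Pi^\perp\cap S^3)$. Otherwise let $D^\pm=\emptyset$. A nonempty $D^\pm$ forms with $D$ a M\"obius image of the standard Hopf link, so it is an orbit of the group of rotations about $D$. In particular, any two of $D$, $D^+$, $D^-$ are disjoint or equal. Lemma \ref{orthogonal} says:
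\begin{itemize}
\item[$(*)$] For almost every $s$ with $|(W_\pm)_s|>0$, there is a round circle $D_s$ such that $\gamma_2(t)\in D_s$ for almost every $t\in(W_\pm)_s$, and $\gamma_1(s)\in D_s^\pm$.
\end{itemize}

\subsection{Lemma}\label{round}{\em There is a round circle $D$ such that $\gamma_2^{-1}(D)$ has positive measure and $\gamma_1(S^1)$ is contained in $D^+$ or in $D^-$.}

\begin{proof}
Since $E_{\sin}>0$, one of the sets $W_\pm$ has positive measure. By $(*)$, there is a circle $D$ such that $P=\gamma_2^{-1}(D)$ has positive measure and $\gamma_1$ meets $D^+\cup D^-$. For almost every $t\in P$, the vector $\gamma_2'(t)$ is tangent to $D$.

Let $s$ be a point where $\gamma_1'(s)$ exists and is nonzero, and where $\gamma_1(s)\notin D$. Invert about $\gamma_1(s)$. The image of $D$ is a bounded round circle. The condition $\sin\theta(s,t)=0$ says that the inverted curve $\gamma_2$ is parallel to $\gamma_1'(s)$ at $t$, and a bounded circle has a prescribed tangent direction at no more than two points. So $\sin\theta(s,t)>0$ for almost every $t\in P$.

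It follows that $P\cap(W_\pm)_s$ has positive measure for one choice of sign. For almost every such $s$, the circle $D_s$ in $(*)$ shares infinitely many points with $D$. Hence $D_s=D$ and $\gamma_1(s)\in D^\pm$.

Thus $\gamma_1(s)\in D\cup D^+\cup D^-$ for almost every $s$, and so for all $s$ by continuity. The lemma follows because $\gamma_1(S^1)$ is connected and meets $D^+\cup D^-$.
\end{proof}

The hypotheses of Lemma \ref{orthogonal} are symmetric in the two curves, so the same argument shows that $\gamma_2$ lies on a round circle. This circle must be $D$. After a M\"obius transformation, $\gamma_1$ and $\gamma_2$ therefore lie on the two components of the standard Hopf link. In this position $\theta=\pi/2$ and $|\gamma_1-\gamma_2|^2=2$, so
$$2\pi^2=E_{\sin}(\gamma_1,\gamma_2)=\tfrac12\,{\rm length}(\gamma_1)\,{\rm length}(\gamma_2).$$
Each curve has nonzero degree onto its circle, since the linking number is nonzero. So both lengths equal $2\pi$, and each curve traverses its circle once, monotonically. Conversely, the standard Hopf link has $E_{\sin}=2\pi^2$. This completes the proof of the Main Theorem. \qed

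\begin{proof}[Proof of Corollary \ref{universal}]
By \eqref{support} and Lemma \ref{invariance}, we have $E_F\geq F(\pi/2)E_{\sin}$. The first claim follows from the Main Theorem.

If $\xi\mapsto|\xi|F(\angle(\xi,e_1))$ is convex, it lies above a linear function that agrees with it at $e_2$. Evaluating at $(\cos\theta,\sin\theta,0)$ gives \eqref{support}.

For $F=(1-\cos\theta)^a$ we check \eqref{support} with $b=-a$. Write $c=\cos\theta$. If $a\geq1$, then $(1-c)^a\geq1-ac$, which suffices. If $0<a<1$, the inequality between weighted geometric and harmonic means gives
$$
(1-c)^a+ac\geq\frac{1-c}{1-(1-a)c}+ac=1-\frac{a(1-a)c^2}{1-(1-a)c}.
$$
Since $\sin\theta=1-c^2/(1+\sin\theta)$, the right-hand side is at least $\sin\theta$ provided that $(1-a)(a+a\sin\theta+c)\leq1$. This holds because $a\sin\theta+c\leq1+a^2/2$ and $(1-a)(1+a+a^2/2)\leq1$.

Finally, the vector $(E_{\sin},E_{|\cos|})$ is the integral of the unit vector $(\sin\theta,|\cos\theta|)$ against $e\,ds\,dt$. Hence its length is at most $E$, and the last claim follows from the Main Theorem.
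\end{proof}

\end{document}
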